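\documentclass[10pt,oneside]{amsart}
\usepackage[a4paper,width=15cm,bottom=4cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,enumerate,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\be}{\mathbf e}
\newcommand{\bm}{\mathbf m}
\newcommand{\bt}{\mathbf t}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Convex lattice polygonal lines with a monotone curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A convex lattice polygonal line of the square $[0,N]^2$ whose curvature is monotone is shown to have $O(N^{16/27+\epsilon})$ vertices. This lowers the exponent $3/5$ in the theorems of Swinnerton-Dyer (1974) and Schmidt (1985) on the number of lattice points of a three times differentiable convex curve.
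\end{abstract}

\maketitle

\section{Introduction}

In 1926, Jarn\'{\i}k~\cite{J} proved that a strictly convex curve of length $N$ passes through $O(N^{2/3})$ points of $\Z^2$, and he constructed curves for which this order is attained. The lattice points of such a curve are the vertices of a convex polygonal line, and lines with about $N^{2/3}$ vertices are now well understood. Acketa and \v Zuni\'c~\cite{AZ} found how many vertices can fit in a square. B\'ar\'any~\cite{Ba}, Vershik~\cite{V} and Sina\u{\i}~\cite{Si} counted the lines joining two opposite corners and showed that most of them follow an arc of parabola. Bureaux and Enriquez~\cite{BE} solved the same problems for a prescribed number of vertices.

Much less is known when the vertices must lie exactly on a smooth curve. This is the side of Jarn\'{\i}k's problem for which the introduction of~\cite{BE} sends the reader to the open questions of~\cite{Sch} and~\cite{BP}. The classical results are the following, where $\epsilon>0$ is arbitrary.
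\begin{enumerate}[\quad\bfseries (a)]\itshape
\item \textup{(Swinnerton-Dyer~\cite{SD}, 1974)} If $\mathcal C$ is a strictly convex curve of class $C^3$, its dilate $N\mathcal C$ contains $O_{\mathcal C,\epsilon}(N^{3/5+\epsilon})$ lattice points.
\item \textup{(Schmidt~\cite{Sch}, 1985)} If $f\in C^3([0,N])$ satisfies $|f|\le N$ and $f'''$ does not vanish, its graph contains $O_\epsilon(N^{3/5+\epsilon})$ lattice points, uniformly in $f$.
\item \textup{(Bombieri and Pila~\cite{BP}, 1989)} If $\mathcal C$ is strictly convex and of class $C^\infty$, then $N\mathcal C$ contains $O_{\mathcal C,\epsilon}(N^{1/2+\epsilon})$ lattice points.
\end{enumerate}
Without any smoothness, Petrov~\cite{P} obtained $o(N^{2/3})$ for the dilates of a fixed strictly convex curve. The parabola $y=\sqrt x$ shows that no exponent below $1/2$ is possible in \textbf{(a)}, \textbf{(b)} or \textbf{(c)}. The central open problem is to decide whether three derivatives already suffice to reach this value.

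\begin{conjecture*}[Schmidt]
The exponent $3/5$ in \textup{\textbf{(b)}} can be replaced by $1/2$.
\end{conjecture*}

The determinant method behind \textbf{(c)} needs more derivatives to go below $3/5$. To our knowledge, the exponents in \textbf{(a)} and \textbf{(b)} have not been improved since they were obtained.

\subsection{Main results}

We improve both of them. We do not prove the conjecture: our exponent is $16/27=0.5925\ldots$

By a \emph{convex lattice polygonal line} we mean a sequence of points $P_i=(x_i,y_i)$ of $\Z^2$, $0\le i\le k$, with $x_0<\dots<x_k$, such that the slopes $s_i$ of the edges $P_{i-1}P_i$ are strictly increasing. Its \emph{width} is $x_k-x_0$, and its \emph{curvature} at an interior vertex $P_i$ is the discrete second derivative
\[
\kappa_i=\frac{2(s_{i+1}-s_i)}{x_{i+1}-x_{i-1}}.
\]
The first result, Theorem~\ref{thm:monotone} of section~\ref{sec:smooth}, is a statement about these lines which contains the improvement of \textbf{(b)}.

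\begin{theorem*}
A convex lattice polygonal line contained in $[0,N]^2$ whose curvatures form a monotone sequence has $O_\epsilon(N^{16/27+\epsilon})$ vertices.

In particular, if $f\in C^3([0,N])$ satisfies $|f|\le N$ and $f'''$ does not vanish, then the graph of $f$ contains $O_\epsilon(N^{16/27+\epsilon})$ lattice points.
\end{theorem*}

The second one, Theorem~\ref{thm:dilates} of the same section, improves \textbf{(a)}. It gives a power saving on Jarn\'{\i}k's bound as soon as the curvature is H\"older continuous.

\begin{theorem*}
Let $\mathcal C$ be a compact strictly convex curve of class $C^{2,\alpha}$, where $0<\alpha\le1$. Then $N\mathcal C$ contains $O_{\mathcal C,\alpha,\epsilon}(N^{16/(24+3\alpha)+\epsilon})$ lattice points. For a curve of class $C^3$, the exponent is $16/27+\epsilon$.
\end{theorem*}

Let us explain where the gain comes from. Suppose that $M$ lattice points are evenly spread along the curve, so that neighbouring points span triangles of area about $\Delta=N^2/M^3$. Swinnerton-Dyer's idea is to count configurations of four neighbouring points, and it may be phrased as follows. The differences of their abscissas and the differences of their ordinates generate a sublattice of rank two of $\Z^3$, of determinant about $\Delta$. There are $O(\Delta^3)$ such lattices, and each occurs a bounded number of times along the curve. Hence $M=O(\Delta^3)$, which is the exponent $3/5$.

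We use five points. There are now about $\Delta^4$ lattices in $\Z^4$, but five points close to a parabola satisfy an approximate equation. We sort the lattices according to a short vector, for which there are $O(\Delta^2)$ choices. Once it is fixed, the approximate equation says that a rational point of a projective plane lies near a strictly convex arc, and this leaves $O(\Delta^{2/3})$ possibilities on average. The resulting inequality $M\le\Delta^{8/3+o(1)}$ is the exponent $16/27$.

\subsection{Organization of the paper}

In section~\ref{sec:corr}, we attach a sublattice of $\Z^4$ to a group of vertices lying close to a parabola, and we bound the number of groups which give the same lattice. In section~\ref{sec:count}, we count the lattices which can arise. In section~\ref{sec:slow}, we deduce a bound for lines whose curvature varies slowly, without assuming that their vertices are evenly spread. In section~\ref{sec:smooth}, we return to smooth curves.

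We write $A\ll B$ for $A=O(B)$, and $A\asymp B$ when $A\ll B\ll A$. Norms are Euclidean. The determinant of a lattice is its covolume in the space which it spans. We shall use several times the following fact: in a lattice $L$ of rank two, a sector of radius $V$ and angle $\vartheta$ contains
\begin{equation}\label{eq:sector}
O(1+\vartheta V^2/\det L)
\end{equation}
primitive vectors. Indeed, in a convex sector, consecutive primitive vectors span with the origin non-overlapping triangles of area at least $\frac12\det L$.

\section{From vertices to sublattices}\label{sec:corr}

Fix an integer $K\ge20$. In this section, implied constants depend only on $K$.

Let $W,\eta>0$ and $\Delta\ge1$. A \emph{cluster of type} $(W,\Delta,\eta)$ is a set of ten points of $\Z^2$ which can be written as
\begin{equation}\label{eq:cluster}
x=x_*+Wt,\qquad y=A+Bt+\frac{\Delta'}{W}\,(t^2+e).
\end{equation}
Here $x_*,A,B\in\R$ and $\Delta'\in(\Delta/2,\Delta]$ are common to the ten points, the ten values of $t$ belong to $[0,1]$ and are at distance at least $1/K$ from each other, and the ten values of $e$ satisfy $|e|\le\eta$.

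Select five points of a cluster, and number them from $0$ to $4$ by increasing abscissa. To any function $z$ on these points we associate the vector $(z_j-z_0)_{1\le j\le4}$ of $\R^4$. We denote by $\bx,\by,\bt,\bt^2,\be$ the vectors associated with $x,y,t,t^2,e$, and we put
\[
L=\Z\bx+\Z\by\subset\Z^4 .
\]
The vectors $\bt$ and $\bt^2$ are bounded, and $|\bt\wedge\bt^2|\asymp1$ because the $t_j$ are separated. If $\eta$ is small enough, it follows that
\begin{equation}\label{eq:frame}
|u\bt+w(\bt^2+\be)|\asymp|u|+|w|\quad(u,w\in\R),\qquad \det L\asymp\Delta,
\end{equation}
and the plane $\R L$ is spanned by $\bt$ and $\bt^2+\be$.

We now describe the approximate equation satisfied by $L$. For $\sigma>-\frac14$ and $0\le z\le1$, let
\[
\theta(\sigma,z)=\frac{2z}{1+\sqrt{1+4\sigma z}} .
\]
This is the solution of $\theta+\sigma\theta^2=z$ for which $1+2\sigma\theta>0$. Given $\delta\in(0,\frac18]$, a vector $\bb=(b_1,\dots,b_4)$ is said to be \emph{spread} if $b_4>0$ and $b_j-b_{j-1}\ge\delta b_4$ for $1\le j\le4$, with $b_0=0$. For such a vector we define a curve of $\R^4$ by
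\[
\gamma_\bb(\sigma)=\bigl(\theta(\sigma,b_j/b_4)^2\bigr)_{1\le j\le4}.
\]
It depends only on the direction of $\bb$. A lattice $L\subset\Z^4$ of rank two is \emph{$(\Delta,\eta)$-admissible} if $\det L\le\Delta/\delta$ and if $L$ has a basis whose first vector $\bb$ is spread and satisfies $|\bb|\le\sqrt\Delta/\delta$ as well as
\begin{equation}\label{eq:adm}
\dist\bigl(\gamma_\bb(\sigma),\R L\bigr)\le\eta/\delta\qquad\text{for some }\sigma\in[-\tfrac14+\delta,\,1/\delta].
\end{equation}

\begin{lemma}\label{lem:select}
There are $\delta,\eta_0>0$, depending only on $K$, such that every cluster of type $(W,\Delta,\eta)$ with $\eta\le\eta_0$ contains five points whose lattice $L$ is $(\Delta,\eta)$-admissible.
\end{lemma}

\begin{proof}
On the cluster, a linear form $mx+ny$ with $(m,n)\in\Z^2$ is equal to a constant plus $ut+w(t^2+e)$, where
\[
(u,w)=(mW+nB,\ n\Delta'/W).
\]
These pairs form a planar lattice of determinant $\Delta'$. Let $(u,w)$ be a shortest nonzero vector of this lattice, and let $H$ be its norm. By Minkowski's theorem, $H\ll\sqrt\Delta$. Put $q(t)=ut+wt^2$.

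The derivative $q'$ has at most one zero, and at most one of the ten values of $t$ is at distance less than $1/(2K)$ from it. Among the other values, we can choose five, $t_0<\dots<t_4$, lying on the same side of this zero. (If $w=0$, any five will do.) On $[t_0,t_4]$ we have both $|q'|\ge|w|/K$ and $|q'|\ge|u|-2|w|$. Changing the sign of $(u,w)$ if necessary, we get that $q'$ is positive and $q'\asymp H$ on this interval.

Since $(m,n)$ is primitive, the vector $\bb=m\bx+n\by$ is part of a basis of $L$. Its coordinates are
\[
b_j=q(t_j)-q(t_0)+O(\eta H).
\]
For small $\delta$ and $\eta_0$, it is therefore spread, and $b_4\asymp|\bb|\asymp H$. The bound on $\det L$ comes from~\eqref{eq:frame}.

To check~\eqref{eq:adm}, put
\[
\theta_j=\frac{q'(t_0)}{b_4}(t_j-t_0),\qquad \sigma=\frac{wb_4}{q'(t_0)^2},\qquad z_j=\frac{q(t_j)-q(t_0)}{b_4}.
\]
Then $\sigma=O(1)$ and $z_j=\theta_j+\sigma\theta_j^2$. Moreover $1+2\sigma\theta_j=q'(t_j)/q'(t_0)$ is positive and of order $1$, and its square is $1+4\sigma z_j$. As $z_j=b_j/b_4+O(\eta)$, we obtain $1+4\sigma b_j/b_4\gg1$. For $j=4$ this says that $\sigma\ge-\frac14+\delta$ if $\delta$ is small. We also obtain $\theta(\sigma,b_j/b_4)=\theta_j+O(\eta)$, whence
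\[
\gamma_\bb(\sigma)=\Bigl(\frac{q'(t_0)}{b_4}\Bigr)^2(\bt^2-2t_0\bt)+O(\eta).
\]
The right-hand side is at distance $O(\eta)$ from the plane spanned by $\bt$ and $\bt^2+\be$.
\end{proof}

For each cluster we fix five points as in Lemma~\ref{lem:select}, and we call $L$ \emph{the lattice of the cluster}. The next lemma shows that little information is lost in passing from a cluster to its lattice.

\begin{lemma}\label{lem:fibre}
Let $\Gamma$ be a convex lattice polygonal line whose slopes lie in an interval of length $S\ge1$. Consider a family of clusters of type $(W,\Delta,\eta)$, with $\eta\le\eta_0$, made of vertices of $\Gamma$ and lying above pairwise disjoint intervals of the $x$-axis. The number of these clusters which have a given lattice $L$ is
\[
O\bigl(S\,(1+\eta W^2/\Delta)\bigr).
\]
\end{lemma}

\begin{proof}
The ratio of the first coordinates of $\by$ and $\bx$ is the slope of a chord of $\Gamma$. By convexity, different clusters of the family give different slopes. It is thus enough to count the bases $(\bx,\by)$ of $L$ which occur.

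We first show that the direction of $\bx$ is determined by $L$ up to $O(\eta)$. Take two clusters with lattice $L$, and let $\tau_j$ denote the values of $t$ for the second one. The vector $(\tau_j-\tau_0)_j$ has norm of order $1$ and belongs to $\R L$. By~\eqref{eq:frame}, it is equal to $u\bt+w(\bt^2+\be)$ with $|u|+|w|\asymp1$. Hence
\[
\tau_j=p(t_j)+O(\eta)\quad(0\le j\le4),\qquad\text{where } p(t)=a+ut+wt^2\text{ and }a=O(1).
\]
The vector $(\tau_j^2-\tau_0^2)_j$ is at distance $O(\eta)$ from $\R L$, so that in the same way $\tau_j^2=\tilde p(t_j)+O(\eta)$ for a polynomial $\tilde p$ of degree at most two. The polynomial $p^2-\tilde p$ has degree at most four and is $O(\eta)$ at five separated points of $[0,1]$. All its coefficients are therefore $O(\eta)$. The coefficients of $t^4$ and $t^3$ are $w^2$ and $2uw$. This gives $|w|\,(|u|+|w|)\ll\eta$, that is $w=O(\eta)$, which is our claim.

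The vectors $\bx$ are thus primitive vectors of $L$ lying in a sector of angle $O(\eta)$ and radius $2W$. By~\eqref{eq:sector} and~\eqref{eq:frame}, there are $O(1+\eta W^2/\Delta)$ of them. Given $\bx$, the vector $\by$ is determined up to sign and up to the addition of a multiple of $\bx$. Adding $\bx$ to $\by$ increases the slope of the chord by $1$, so at most $2(S+1)$ vectors $\by$ are possible.
\end{proof}

\section{The number of admissible lattices}\label{sec:count}

In this section $\delta$ is fixed, and implied constants depend only on $\delta$.

\begin{theorem}\label{thm:count}
There exists $c=c(\delta)>0$ such that, if $\Delta\ge1$ and $\eta\Delta^{8/3}\le c$, the number of $(\Delta,\eta)$-admissible lattices is $O(\Delta^{8/3}\log2\Delta)$.
\end{theorem}

\begin{remark}
A volume heuristic suggests that about $\eta\Delta^4$ lattices are admissible when $\eta$ is not too small. If this could be proved down to $\eta=\Delta^{-2}$, one would expect the exponent $4/7$. We have no proof of this, and five points should not be expected to give more.
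\end{remark}

\subsection{Reduction to flags and proof of Theorem~\ref{thm:count}}

The \emph{height} of a rational plane $\Pi\subset\R^4$ is the determinant of $\Pi\cap\Z^4$. For $h,D\ge1$, let $F(h,D)$ be the number of pairs $(\ba,\Pi)$ such that:
\begin{itemize}
\item $\ba$ is a spread primitive vector of $\Z^4$, with $h/2<|\ba|\le h$;
\item $\Pi$ is a rational plane containing $\ba$, whose height lies in $(D/2,D]$;
\item $\dist(\gamma_\ba(\sigma),\Pi)\le\eta/\delta$ for some $\sigma\in[-\frac14+\delta,1/\delta]$.
\end{itemize}
Sorting lattices according to a short vector is a classical device, see for instance~\cite{Sch68}. The estimate that we need is the following one, proved in section~\ref{sec:flags}.

\begin{lemma}\label{lem:flags}
Under the assumptions of Theorem~\ref{thm:count}, for all $h\ge1$ and $1\le D\le2\Delta/\delta$,
\[
F(h,D)\ll h^{10/3}D+\eta^{3/2}D^6 .
\]
\end{lemma}

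\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $L$ be admissible, and let $\bb$ be as in the definition. Write $\bb=j\ba$, with $j\ge1$ and $\ba$ primitive in $\Z^4$, and let $\Pi=\R L$. The pair $(\ba,\Pi)$ is counted by $F(h,D)$ for some powers of two $h\le2\sqrt\Delta/\delta$ and $D\le2\Delta/\delta$.

Conversely, fix such a pair and complete $\ba$ to a basis $(\ba,\ba')$ of $\Pi\cap\Z^4$. A lattice $L$ leading to this pair has a basis $(j\ba,\ i\ba+l\ba')$ with $0\le i<j$ and $l\ge1$, where $j\ll\sqrt\Delta/h$ and $jl\ll\Delta/D$. The number of these lattices is
\[
\ll\sum_{j\ll\sqrt\Delta/h}j\cdot\frac{\Delta}{jD}\ll\frac{\Delta^{3/2}}{hD}.
\]
By Lemma~\ref{lem:flags}, the number of admissible lattices is therefore
\[
\ll\Delta^{3/2}\sum_{h,D}\Bigl(h^{7/3}+\frac{\eta^{3/2}D^5}{h}\Bigr)\ll\Delta^{8/3}\log2\Delta+\eta^{3/2}\Delta^{13/2},
\]
the sum being over powers of two. The last term is $O(\Delta^{5/2})$.
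\end{proof}

\subsection{Absence of inflection points}

The planes which contain a given spread vector form a projective plane, in which $\gamma$ traces an arc. The following lemma says that this arc has no inflection point. This is the reason for which we chose, in Lemma~\ref{lem:select}, five points on which the short linear form is monotone.

\begin{lemma}\label{lem:wronskian}
For every spread vector $\bb$ and every $\sigma>-\frac14$, the four vectors $\bb$, $\gamma_\bb(\sigma)$, $\gamma_\bb'(\sigma)$, $\gamma_\bb''(\sigma)$ are linearly independent.
\end{lemma}

\begin{proof}
Suppose that the function
\[
\Phi(z)=a_0z+a_1\theta^2+a_2\,\partial_\sigma(\theta^2)+a_3\,\partial_\sigma^2(\theta^2),\qquad\theta=\theta(\sigma,z),
\]
vanishes at the four points $b_j/b_4$. It also vanishes at $0$, so it has five zeros in $[0,1]$. We must show that all the $a_i$ are zero.

For $\sigma=0$, the expansion $\theta^2=z^2-2\sigma z^3+5\sigma^2z^4+O(\sigma^3)$ gives $\Phi=a_0z+a_1z^2-2a_2z^3+10a_3z^4$, and the conclusion follows.

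For $\sigma\ne0$, use the variable $r=\sqrt{1+4\sigma z}>0$. We have
\[
z=\frac{r^2-1}{4\sigma},\qquad\theta^2=\frac{(r-1)^2}{4\sigma^2},\qquad\partial_\sigma r=\frac{r-r^{-1}}{2\sigma},\qquad\partial_\sigma(r^{-1})=\frac{r^{-3}-r^{-1}}{2\sigma},
\]
and $\partial_\sigma(r^2)=(r^2-1)/\sigma$. Thus $\Phi$ is a linear combination of the five powers $1,r^2,r,r^{-1},r^{-3}$. By Descartes' rule of signs, such a combination cannot have five positive zeros unless it is trivial. Now $r^{-3}$ appears only in $\partial_\sigma^2(\theta^2)$, with a nonzero coefficient, so that $a_3=0$. Among the three remaining functions, $r^{-1}$ appears only in $\partial_\sigma(\theta^2)$, so that $a_2=0$. The coefficients of $r$ and $r^2$ then give $a_1=a_0=0$.
\end{proof}

\subsection{Rational points near a convex arc}

The next lemma is Jarn\'{\i}k's triangle argument in projective form. The separate treatment of collinear points is the familiar one from Huxley's work on points close to a curve, see~\cite{H}. What matters here is that the bound holds for an arbitrary lattice.

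\begin{lemma}\label{lem:arc}
Let $\varphi$ be a $C^2$ function on an interval $I\subset[-1,1]$, with $|\varphi|,|\varphi'|\ll1$ and $|\varphi''|\asymp1$. Let $\Lambda$ be a lattice of $\R^3$ of determinant $d$, and let $V>0$ and $0<\eta\le1$. Let $\mathcal V$ be a set of primitive vectors $v=(v_0,v_1,v_2)$ of $\Lambda$ such that
\[
|v|\le V,\qquad v_0>0,\qquad\xi(v):=v_1/v_0\in I,\qquad v_2/v_0=\varphi(\xi(v))+O(\eta).
\]
If $\eta^{3/2}V^3/d$ is smaller than a suitable constant, then
\[
\#\mathcal V\ll1+\frac V{d^{1/3}}+\sum_{\Lambda'}\frac{\sqrt\eta\,V^2}{\det\Lambda'},
\]
where $\Lambda'$ runs over the lattices of rank two which are the intersection of $\Lambda$ with a plane and satisfy $\det\Lambda'\ll\sqrt\eta\,V^2$.
\end{lemma}

\begin{proof}
Let $v,v',v''\in\mathcal V$ have abscissas $\xi_1\le\xi_2\le\xi_3$. By the mean value theorem for divided differences, there is $\xi\in I$ such that
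\begin{equation}\label{eq:det}
\frac{\det(v,v',v'')}{v_0v_0'v_0''}=\frac{\varphi''(\xi)}2(\xi_2-\xi_1)(\xi_3-\xi_2)(\xi_3-\xi_1)+O\bigl(\eta(\xi_3-\xi_1)\bigr).
\end{equation}
Recall also that $\det(v,v',v'')$ is a multiple of $d$.

Choose a maximal subset of $\mathcal V$ whose abscissas are at distance at least $C\sqrt\eta$ from each other, and call its elements the centres. If the constant $C$ is large enough, the main term dominates in~\eqref{eq:det} for any three centres. They are thus linearly independent, and $d\ll V^3(\xi_3-\xi_1)^3$. Consequently, the number of centres is $O(1+Vd^{-1/3})$.

Attach each element of $\mathcal V$ to a centre whose abscissa differs from its own by less than $C\sqrt\eta$. By~\eqref{eq:det}, three vectors of the same group have a determinant $O(\eta^{3/2}V^3)$, which must be zero by assumption. A group of $n\ge2$ vectors therefore spans a plane. Let $\Lambda'$ be the intersection of $\Lambda$ with this plane. The group lies in a convex sector of angle $O(\sqrt\eta)$ and radius $V$, and the proof of~\eqref{eq:sector} gives
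\[
1\le n-1\ll\sqrt\eta\,V^2/\det\Lambda'.
\]
Finally, a given plane contains at most two centres, so each $\Lambda'$ arises from at most two groups.
\end{proof}

\subsection{Counting flags}\label{sec:flags}

We need a last elementary estimate.

\begin{lemma}\label{lem:bilinear}
Let $n\in\{3,4\}$ and $U,V\ge1$. The number of pairs of nonzero orthogonal vectors $u,v\in\Z^n$ with $|u|\le U$ and $|v|\le V$ is $O((UV)^{n-1})$.
\end{lemma}

\begin{proof}
We may assume $U\le V$. Let $u_0$ be primitive, with $|u_0|\le U$. The lattice $u_0^\perp\cap\Z^n$ has determinant $|u_0|$ and contains $n-1$ independent vectors of norm at most $|u_0|\le V$. It thus has $O(V^{n-1}/|u_0|)$ vectors of norm at most $V$. Since $u_0$ has at most $U/|u_0|$ positive multiples of norm at most $U$, the number of pairs is $\ll UV^{n-1}\sum_{|u_0|\le U}|u_0|^{-2}\ll(UV)^{n-1}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flags}]
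Suppose first that $D\le h^{2/3}$. A rational plane is determined by the exterior product of a basis of its integer points. This is an integer vector whose norm is the height of the plane, and whose coordinates satisfy $p_{12}p_{34}-p_{13}p_{24}+p_{14}p_{23}=0$. By Lemma~\ref{lem:bilinear} with $n=3$, there are $O(D^4)$ planes of height at most $D$. By~\eqref{eq:sector}, a plane of height greater than $D/2$ contains $O(1+h^2/D)$ primitive vectors of norm at most $h$. Hence $F(h,D)\ll D^3h^2\le Dh^{10/3}$.

Suppose now that $D>h^{2/3}$, and fix $\ba$. Let $\Lambda$ be the orthogonal projection of $\Z^4$ on $\ba^\perp$. It is a lattice of determinant $d=1/|\ba|$. A rational plane $\Pi$ containing $\ba$ projects onto the line of a primitive vector $v$ of $\Lambda$, and its height is $|\ba|\,|v|$. The planes that we count thus satisfy $|v|\le V:=2D/h$. In the same way, the intersections $\Lambda'$ of $\Lambda$ with rational planes correspond to the hyperplanes $\bm^\perp$, where $\bm\in\Z^4$ is primitive and orthogonal to $\ba$. For these we have $\det\Lambda'=|\bm|/|\ba|$.

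Let $G(\sigma)$ be the projection of $\gamma_\ba(\sigma)$ on $\ba^\perp$. The directions of spread vectors form a compact set. By Lemma~\ref{lem:wronskian}, the function $G$ is therefore bounded in $C^3$ and satisfies $|\det(G,G',G'')|\asymp1$ on $[-\frac14+\frac\delta2,\,2/\delta]$, uniformly in $\ba$. Given $\sigma_0\in[-\frac14+\delta,1/\delta]$, take the orthonormal coordinates of $\ba^\perp$ obtained from $G,G',G''$ at $\sigma_0$ by the Gram--Schmidt process. There is a constant $\rho>0$ such that, for $|\sigma-\sigma_0|\le2\rho$, we can write
\[
G=G_0\cdot(1,\xi,\varphi(\xi)),\qquad\text{with}\quad G_0\asymp1,\quad\xi'\asymp1,\quad|\xi|\le1,\quad|\varphi|,|\varphi'|\ll1 .
\]
The identity $\det(G,G',G'')=(G_0\xi')^3\varphi''(\xi)$ shows that $|\varphi''|\asymp1$. Assume that $\gamma_\ba(\sigma)$ is at distance at most $\eta/\delta$ from $\Pi$, with $|\sigma-\sigma_0|\le\rho$. Then $G(\sigma)$ is at distance at most $\eta/\delta$ from $\R v$. Since $\eta\le c$ is small, one of the vectors $\pm v$ satisfies the conditions of Lemma~\ref{lem:arc}.

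The smallness assumption of that lemma holds if $c$ is small enough, because
\[
\eta^{3/2}V^3/d\ll\eta^{3/2}D^3\ll c^{3/2}/\Delta .
\]
Applying it to $O(1)$ values of $\sigma_0$, we find that the number of planes $\Pi$ attached to $\ba$ is
\[
\ll\frac D{h^{2/3}}+\sum_{\substack{\bm\perp\ba\\0<|\bm|\ll\sqrt\eta D^2/h}}\frac{\sqrt\eta\,D^2}{h\,|\bm|}.
\]
We now sum over the $O(h^4)$ vectors $\ba$. The first term contributes $O(h^{10/3}D)$. For the second one, we group the vectors $\bm$ according to the power of two $U$ such that $U/2<|\bm|\le U$. By Lemma~\ref{lem:bilinear} with $n=4$, its contribution is
\[
\ll\sum_{U\ll\sqrt\eta D^2/h}(hU)^3\,\frac{\sqrt\eta\,D^2}{hU}\ll\eta^{3/2}D^6.\qedhere
\]
\end{proof}

\section{Lines with a slowly varying curvature}\label{sec:slow}

Both of our main results will follow from the next theorem.

\begin{theorem}\label{thm:slow}
Let $0<\alpha\le1$, $\epsilon>0$ and $X,S\ge1$. Let $\Gamma$ be a convex lattice polygonal line of width at most $X$, whose slopes lie in an interval of length $S$. Suppose that $\kappa_i\le S/X$ for all $i$, and that
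\begin{equation}\label{eq:variation}
\sum_l|\kappa_{j_l}-\kappa_{i_l}|^{1/\alpha}\le(S/X)^{1/\alpha}\qquad\text{whenever } i_1<j_1\le i_2<j_2\le\cdots.
\end{equation}
Then the number of vertices of $\Gamma$ is
\[
O_{\alpha,\epsilon}\Bigl((XS)^\epsilon\,(X^{16}S^{11})^{1/(24+3\alpha)}\Bigr).
\]
\end{theorem}

\begin{remark}
The line with vertices $(i,i^2)$, $0\le i\le X$, satisfies the assumptions with $\alpha=1$ and $S=2X$. The bound is then $X^{1+2\epsilon}$, so it is essentially attained in this case.
\end{remark}

The vertices may be very unevenly distributed, and we have to find the scales at which clusters occur. We do this by a subdivision argument, similar in spirit to the broad--narrow decomposition of Bourgain and Guth~\cite{BG}.

\begin{proof}
Choose $K\ge20$ so large that $\log19/\log K\le\epsilon/2$. Let $\delta$ and $\eta_0$ be given by Lemma~\ref{lem:select}, and let $c\le\eta_0$ be suitable for Theorem~\ref{thm:count}. Implied constants may now depend on $\alpha$ and $\epsilon$. Put
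\[
M=(X^{16}S^{11})^{1/(24+3\alpha)},\qquad W_0=\frac XM,\qquad\Delta_0=\frac SX\,W_0^3,\qquad\omega=\frac c2\cdot\frac S{XM^\alpha}.
\]
The value of $M\ge1$ is chosen so that
\begin{equation}\label{eq:calibration}
S\Delta_0^{8/3}=M^\alpha .
\end{equation}

\emph{Blocks.} Going from left to right, we divide the interior vertices of $\Gamma$ into blocks of consecutive vertices. Each block is taken as long as possible, subject to two conditions: its width is less than $W_0$, and its curvatures differ from each other by at most $\omega$. At most $M$ blocks are stopped by the first condition. By~\eqref{eq:variation}, at most $(2/c)^{1/\alpha}M$ are stopped by the second one. There are thus $O(M)$ blocks.

\emph{Cells.} Place each block above a half-open interval of length $W_0$, and divide this interval into $K^n$ equal half-open parts. The vertices of the block lying above one of these parts form a \emph{cell of level $n$}. Each cell of level $n$ has $K$ children of level $n+1$, and we say that it is \emph{rich} if at least $20$ of them are nonempty. Let $\nu_n$ be the number of nonempty cells of level $n$, and let $R_n$ be the number of rich ones. Then $\nu_0\ll M$ and
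\begin{equation}\label{eq:tree}
\nu_{n+1}\le19\,\nu_n+KR_n .
\end{equation}

\emph{Rich cells contain clusters.} Consider a rich cell of level $n$, lying above $[x_*,x_*+W)$ with $W=W_0K^{-n}$. Let $\lambda$ be the largest curvature of its vertices, and put $\Delta'=\lambda W^3/2$. For three consecutive vertices of the cell,
\begin{equation}\label{eq:triangle}
1\le\det(P_i-P_{i-1},P_{i+1}-P_i)=\frac{\kappa_i}2(x_i-x_{i-1})(x_{i+1}-x_i)(x_{i+1}-x_{i-1}).
\end{equation}
Hence $1\le\Delta'\le\Delta_0/2$. Let $\Delta$ be the power of two such that $\Delta/2<\Delta'\le\Delta$, so that $1\le\Delta\le\Delta_0$.

Subtract $\lambda(x_i-x_*)^2/2$ from the ordinates of the vertices of the cell. The curvatures of the resulting polygonal line lie in $[-\omega,0]$. Its slopes therefore differ by at most $\omega W$, and it stays within $\omega W^2$ of the graph of an affine function. In other words, all the vertices of the cell have the form~\eqref{eq:cluster} with
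\[
|e|\le\eta:=2\omega W^3/\Delta .
\]
Taking one vertex in every second nonempty child, we get a cluster of type $(W,\Delta,\eta)$.

\emph{The number of rich cells.} Fix $n$ and $\Delta$. The clusters coming from different cells lie above disjoint intervals. By~\eqref{eq:calibration},
\[
\eta\Delta^{8/3}=2\omega W^3\Delta^{5/3}\le cM^{-\alpha}\Delta_0^{8/3}=c/S\le c .
\]
We may thus apply Lemma~\ref{lem:select}, Lemma~\ref{lem:fibre} and Theorem~\ref{thm:count}. The number of rich cells with these values of $n$ and $\Delta$ is
\[
\ll S\bigl(\Delta^{8/3}+\eta W^2\Delta^{5/3}\bigr)\log2\Delta .
\]
Here $S\Delta^{8/3}\le M^\alpha\le M$. Moreover, since $W_0^2/\Delta_0=M/S$,
\[
S\eta W^2\Delta^{5/3}=2S\omega W^5\Delta^{2/3}\le cSM^{-\alpha}\Delta_0^{5/3}W_0^2=cW_0^2/\Delta_0\le M .
\]
Summing over the powers of two $\Delta\le\Delta_0\le SX^2$, we get $R_n\ll M\log^2(2XS)$.

\emph{Conclusion.} Let $n_1$ be the smallest integer $n\ge0$ such that $W_0K^{-n}\le1$. Then $n_1\le1+\log X/\log K$, and a cell of level $n_1$ has at most one vertex. By~\eqref{eq:tree}, the number of interior vertices of $\Gamma$ is
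\[
\nu_{n_1}\le19^{n_1}\Bigl(\nu_0+K\sum_{n<n_1}R_n\Bigr)\ll X^{\epsilon/2}M\log^3(2XS)\ll(XS)^\epsilon M.\qedhere
\]
\end{proof}

\section{Back to smooth curves}\label{sec:smooth}

Suppose that the vertices of a polygonal line lie on the graph of a function $f$ of class $C^2$. The Hermite--Genocchi formula for divided differences says that
\begin{equation}\label{eq:HG}
\kappa_i\ \text{ is the mean value of }\ f''(a_0x_{i-1}+a_1x_i+a_2x_{i+1}),
\end{equation}
where $(a_0,a_1,a_2)$ is uniformly distributed on the simplex $\{a_j\ge0,\ a_0+a_1+a_2=1\}$.

\subsection{Schmidt's problem}

\begin{theorem}\label{thm:monotone}
Let $N\ge2$ and $\epsilon>0$.
\begin{enumerate}[\upshape(i)]
\item A convex lattice polygonal line contained in $[0,N]^2$ whose curvatures form a monotone sequence has $O_\epsilon(N^{16/27+\epsilon})$ vertices.
\item Let $f$ be a $C^2$ function on an interval contained in $[0,N]$, with $|f|\le N$. If $f''$ is monotone and vanishes at most once, the graph of $f$ contains $O_\epsilon(N^{16/27+\epsilon})$ lattice points. This applies in particular when $f$ is of class $C^3$ and $f'''$ does not vanish.
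\end{enumerate}
\end{theorem}

\begin{proof}
(i) The slopes lie in $[-N,N]$. We sort them into the class $[-1,1]$ and the classes $\pm(2^{m-1},2^m]$, $m\ge1$. By~\eqref{eq:triangle} and by their definition, the curvatures lie in $[N^{-3},2N]$. We sort them into the classes $(\lambda/2,\lambda]$, where $\lambda$ is an integer power of two. Slopes and curvatures are both monotone, so we can cut the line into $O(\log N)$ pieces, in each of which the edges have their slopes in one class and the interior vertices have their curvatures in one class.

Consider a piece which has an interior vertex. Let $X\ge1$ be its width, let $(\lambda/2,\lambda]$ be the class of its curvatures, and let $S_0=2^m\ge1$ be the bound for the absolute values of the slopes in its class. Since the piece is contained in $[0,N]^2$, we have $XS_0\le2N$. Its total increase of slope is at most $2S_0$, and it is equal to
\[
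\sum_i\frac{\kappa_i}2(x_{i+1}-x_{i-1})\ge\frac{\lambda X}4 .
\]
Hence $\lambda\le S/X$ with $S=8S_0$. As the curvatures are monotone, their total variation is at most $\lambda$, and~\eqref{eq:variation} holds with $\alpha=1$. We have $XS\le16N$ and $X^{16}S^{11}\le(XS)^{16}$. By Theorem~\ref{thm:slow}, the piece has $O_\epsilon(N^{16/27+\epsilon/2})$ vertices, which proves (i).

(ii) Cutting the interval at the possible zero of $f''$, and replacing $f$ by $-f$ if necessary, we may assume that $f$ is strictly convex. The lattice points of its graph are then the vertices of a convex lattice polygonal line, which an integer translation brings into $[0,3N]^2$. Its curvatures are monotone by~\eqref{eq:HG}, and (i) applies.
\end{proof}

\subsection{Dilates of a fixed curve}

\begin{theorem}\label{thm:dilates}
Let $0<\alpha\le1$, and let $\mathcal C$ be a compact strictly convex arc, or closed curve, of class $C^{2,\alpha}$. For all $\epsilon>0$ and all real $N\ge1$, every translate of $N\mathcal C$ contains
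\[
O_{\mathcal C,\alpha,\epsilon}\bigl(N^{16/(24+3\alpha)+\epsilon}\bigr)
\]
lattice points. The curvature of $\mathcal C$ is allowed to vanish.
\end{theorem}

\begin{proof}
We cut $\mathcal C$ into finitely many arcs, each of which becomes, after a symmetry of $\Z^2$, the graph of a strictly convex function of class $C^{2,\alpha}$ on a compact interval. There is then a constant $C\ge1$, depending only on $\mathcal C$, such that any translate of the corresponding arc of $N\mathcal C$ is the graph of a function $f$, on an interval of length at most $X:=CN$, with
\[
|f'|\le C,\qquad0\le f''\le C/N,\qquad|f''(x)-f''(x')|\le CN^{-1-\alpha}|x-x'|^\alpha .
\]
Its lattice points are the vertices of a convex lattice polygonal line. By~\eqref{eq:HG}, we have $\kappa_i\le C/N$ and, for $i<j$,
\[
|\kappa_j-\kappa_i|^{1/\alpha}\le(C/N)^{1/\alpha}\,\frac{x_{j+1}-x_{i-1}}N .
\]
If $i_1<j_1\le i_2<j_2\le\cdots$, the intervals $[x_{i_l-1},x_{j_l+1}]$ cover each edge at most three times. The left-hand side of~\eqref{eq:variation} is thus at most $3C\,(C/N)^{1/\alpha}$. All the assumptions of Theorem~\ref{thm:slow} hold with $S=3C^3$, and the result follows.
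\end{proof}

\end{document}
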